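\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\textbf{Existence and stability of multi-galaxy solutions for the gravitational Vlasov--Poisson system}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct solutions of the three-dimensional gravitational Vlasov--Poisson system that split, as $t\to+\infty$, into $N$ prescribed spherical galaxies. The centres follow a prescribed hyperbolic, parabolic or hyperbolic-parabolic orbit of the $N$-body problem, and the masses are arbitrary. Each galaxy is treated as an integrable system under a perturbation that decays polynomially in time. In the hyperbolic case, every star converges to a quasiperiodic motion around the centre of its galaxy.

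For polytropes with a common exponent $0<k<3/2$, we also prove that hyperbolic configurations are orbitally stable for all future times, under an explicit condition on the relative velocities which is automatic for equal masses. The monotonicity formula behind this result shows, in addition, that every bounded compactly supported solution has an asymptotic distribution of velocities.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The basic model of stellar dynamics \cite{BT} is the Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_t f+v\cdot\nabla_x f-\nabla U_f\cdot\nabla_v f=0,\qquad
U_f=-\frac1{|x|}*\rho_f,\qquad \rho_f=\int f\,dv,
\end{equation}
where $f(t,x,v)\ge0$ is the density of stars at $z=(x,v)\in\R^3\times\R^3$. Its solutions are global \cite{Pf,LP}, and its steady states represent isolated galaxies. Their stability theory goes back to Antonov \cite{An}. Nonlinear orbital stability was established by Guo and Rein \cite{GR1,GR2} for minimizers of energy-Casimir functionals, and by Lemou, M\'ehats and Rapha\"el \cite{LMR} for general isotropic decreasing models.

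These galaxies are the solitons of \eqref{VP}, which raises the multi-soliton problem. Are there solutions made, for all large times, of several galaxies moving apart like Newtonian point masses? Are such solutions stable? For the quantum counterpart of \eqref{VP}, the gravitational Hartree equation, two-solitons were constructed by Krieger, Martel and Rapha\"el \cite{KMR}, and $N$-solitons by Wu \cite{Wu}. For \eqref{VP}, Jang and Seok \cite{JS} found rigidly rotating pairs of galaxies. To our knowledge, both questions have remained open for \eqref{VP}, even for two identical polytropes. This paper answers the first for the whole class of \cite{LMR}, and the second for a family of polytropes.

The constructions for the Hartree equation build an approximate solution of very high order by inverting an elliptic operator. Here one would have to invert the derivative along the quasiperiodic motion of the stars, which has an infinite-dimensional kernel and small divisors. Nor can one appeal to asymptotic stability, which is not known for galaxies (see \cite{CL,HS} for long-time and linear results).

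Our description of individual stars draws on non-autonomous KAM theory. After Fortunati--Wiggins \cite{FW} and Canadell--de la Llave \cite{CdlL}, Scarcella \cite{Sca} studied perturbations of integrable Hamiltonians that decay polynomially in time (see \cite{Sca2} for an application to celestial mechanics). He integrates the perturbation from $t=\pm\infty$ along the unperturbed flow. This costs one power of $t$ in the actions and two in the angles. No small divisor appears, so all the invariant tori can be handled at once. The stars of a spherical galaxy move in an integrable Hamiltonian, and the tide of a receding neighbour decays polynomially. The new feature is that the perturbation also contains the unknown response of the galaxy itself, whose decay has to be proved.

We now give the definitions. Let $\X$ be the set of bounded, nonnegative, compactly supported measurable functions on $\R^6$. By a \emph{solution} we always mean the unique global solution of \eqref{VP} with a datum in $\X$ (Proposition \ref{cauchy}). A \emph{star} is a characteristic on which $f>0$.

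\begin{definition}
A galaxy is a nonzero $F\in\X$ such that $U_F$ is radial and
\[
F=\Phi(h),\qquad h(x,v)=\tfrac12|v|^2+U_F(x),
\]
where $\Phi$ is continuous, vanishes on $[E,+\infty)$ for some cut-off energy $E<0$, and is strictly decreasing on $(-\infty,E]$.
\end{definition}

Examples are the polytropes $\Phi(e)=(E-e)_+^k$ with $0<k<7/2$, and the King models $\Phi(e)=(\exp(E-e)-1)_+$. We write $F[a,u](x,v)=F(x-a,v-u)$.

Consider galaxies $F_j=\Phi_j(h_j)$, $1\le j\le N$, with masses $M_j$ and cut-off energies $E_j$. Let $\varphi_j^t$ be the flow of $h_j$. Its orbits of negative energy are quasiperiodic, with at most two frequencies. The associated $N$-body problem is
\begin{equation}\label{Nbody}
\ddot a=\A(a),\qquad \A_j(a)=\sum_{i\ne j}M_i\frac{a_i-a_j}{|a_i-a_j|^3}.
\end{equation}

\begin{definition}
Let $a$ solve \eqref{Nbody}. A solution $f$ is a positive $N$-galaxy solution along $a$ if
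\[
f(t)-\sum_j F_j[a_j(t),\dot a_j(t)]\longrightarrow0\quad\text{in }L^1\cap L^\infty\text{ as }t\to+\infty.
\]
Negative $N$-galaxy solutions are defined in the same way with $t\to-\infty$.
\end{definition}

Theorem \ref{ThmA} gives the existence of these solutions. Its proof closes a loop. If the perturbing force is integrable in time, integration from infinity shows that no star leaves its galaxy. If no star leaves, the galaxies exchange energy only through tides, and conservation of energy makes the perturbing force integrable.

Theorem \ref{ThmB} concerns stability. For general data stars may escape, form clumps and travel between the galaxies. We control them with a monotonicity formula whose interfaces are placed by a maximization problem, in such a way that they avoid concentrations of mass. Joining the two theorems at a finite time, as past and future are joined in \cite{Sca}, we describe a distant encounter of $N$ galaxies for all $t\in\R$.

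\section{Main results}

Throughout, $N\ge2$, and $R\ge 1$ is such that $|x|,|v|\le R$ on each of the compact sets $K_j=\{h_j\le E_j/2\}$. We use the norm
\[
\|g\|=\int(1+|v|^2)|g|\,dz.
\]

\subsection{Existence}

Our hypotheses are
\begin{equation}\label{HA}\tag{$*$}
\begin{cases}
F_1,\dots,F_N\text{ are galaxies},\\
a\text{ solves \eqref{Nbody} for large }t,\\
a_j(t)=tv_j+t^{2/3}w_j+o(t^{2/3})\text{ as }t\to+\infty,\\
(v_i,w_i)\ne(v_j,w_j)\text{ for }i\ne j.
\end{cases}
\end{equation}
They cover all hyperbolic motions, and all parabolic and hyperbolic-parabolic motions whose clusters have limit shapes. Such motions exist for any masses \cite{MV,PT}. Put $\alpha=1$ if the $v_j$ are distinct (the hyperbolic case), and $\alpha=2/3$ otherwise. Since $\ddot a=O(t^{-4/3})$, we have $\dot a_j=v_j+O(t^{-1/3})$. Hence there is $c_0>0$ such that, for large $t$,
\begin{equation}\label{sep}
|a_i-a_j|\ge c_0\max\{t^\alpha,\ t|\dot a_i-\dot a_j|\}\qquad(i\ne j).
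\end{equation}

\begin{theoremx}\label{ThmA}
Assume \eqref{HA}. There is a continuous positive $N$-galaxy solution $f$ along $a$, with $f\le\max_j\sup F_j$. There are $t_0$ and $C$ such that, for $t\ge t_0$, the support of $f(t)$ lies within distance $C$ of the set $\{(a_j(t),\dot a_j(t))\}_j$ and
\[
\Big\|f(t)-\sum_jF_j[a_j(t),\dot a_j(t)]\Big\|_{L^1}\le Ct^{-3\alpha}.
\]
In the hyperbolic case, for every star $Z(t)$ there are $j$ and $z_\infty\in K_j$ with
\begin{equation}\label{stars}
|Z(t)-(a_j(t),\dot a_j(t))-\varphi_j^t(z_\infty)|\le Ct^{-1/2}\qquad(t\ge t_0).
\end{equation}
In that case $C$ depends only on $c_0$ and the galaxies, and $t_0$ can be any number $t_0\ge C$ such that \eqref{sep} holds on $[t_0,+\infty)$.
\end{theoremx}

The galaxies may have different profiles, and the rate $t^{-3\alpha}$ is the size of the tidal force. We do not claim that $f$ is unique or of class $C^1$.

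The solution will be a limit of solutions with exact data at a large time,
\begin{equation}\label{final}\tag{$\star$}
f(T)=\sum_jF_j[x_j,u_j].
\end{equation}
For such a solution, let $f_j$ be the $j$-th term transported by the characteristics of $f$, and let $\xi_j=M_j^{-1}\int xf_j\,dz$. In the frame of $\xi_j$, the density and the perturbing field are
\[
g_j(t,x,v)=f_j(t,x+\xi_j,v+\dot\xi_j),\qquad
G_j(t,x)=\nabla U_f(t,x+\xi_j)+\ddot\xi_j-\nabla U_{F_j}(x).
\]
Thus $g_j$ is constant along the solutions of $\ddot x=-\nabla U_{F_j}(x)-G_j(t,x)$. Theorem \ref{ThmA} follows from the next estimate, which is uniform in $T$.

\begin{theorem}\label{Thm1}
Let $\alpha\in\{2/3,1\}$ and $c_0>0$. There are $t_*$ and $C$, depending only on $c_0$ and the galaxies, with the following property. Let $t_*\le t_1\le T$, let $f$ satisfy \eqref{final}, and suppose that $\xi$ satisfies \eqref{sep} on $[t_1,T]$. Then, on this interval,
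\begin{gather}
\|g_j-F_j\|_{L^1}\le Ct^{-3\alpha},\qquad |\ddot\xi-\A(\xi)|\le Ct^{-7\alpha},\qquad
\sup_{|x|\le R}|G_j|\le Ct^{\frac12-3\alpha},\label{est1}\\
\Phi_j\big(h_j+Ct^{\frac32-3\alpha}\big)\le g_j\le\Phi_j\big(h_j-Ct^{\frac32-3\alpha}\big).\label{est2}
\end{gather}
\end{theorem}

\subsection{Stability}

Here we assume
\begin{equation}\label{HB}\tag{$**$}
\begin{cases}
F_j=(E_j-h_j)_+^k\text{ are galaxies with the same exponent }0<k<3/2,\\
v_1,\dots,v_N\in\R^3,\qquad |v_i-v_j|^2>2|E_i-E_j|\text{ for }i\ne j,\\
\Lambda\ge\max_j\sup F_j.
\end{cases}
\end{equation}
By scaling, the masses can be chosen freely. For equal masses, the second line says only that the velocities are distinct.

\begin{theoremx}\label{ThmB}
Assume \eqref{HB}. There are $\varepsilon_0,T_0,C>0$ with the following property. Let $T\ge T_0$, and let $f\le\Lambda$ be a solution such that
\[
\varepsilon:=\Big\|f(T)-\sum_jF_j[x_j,v_j]\Big\|\le\varepsilon_0,\qquad |x_j-Tv_j|\le\varepsilon_0T.
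\]
Set $\delta=\varepsilon+T^{-1}\log T$. For every $t\ge T$ there are $a_j(t)\in\R^3$ with
\begin{gather}
\Big\|f(t)-\sum_jF_j[a_j(t),v_j]\Big\|\le C\delta^{1/2},\label{B1}\\
|a_j(t)-x_j-(t-T)v_j|\le C\delta^{1/2}(1+t-T).\label{B2}
\end{gather}
\end{theoremx}

No symmetry is assumed, and the constants do not depend on the support of $f(T)$. The theorem applies in particular to smooth data. The two theorems combine as follows.

\begin{corollary}\label{flyby}
Assume \eqref{HB}, and let $y_j\in\R^3$ satisfy $y_i+tv_i\ne y_j+tv_j$ for all $t\in\R$ and $i\ne j$. For large $\lambda$, let $a^\lambda$ be the solution of \eqref{Nbody} with data $(\lambda y_j,v_j)$ at $t=0$. There are a negative $N$-galaxy solution $f$ along $a^\lambda$ and points $a_j(t)$ such that, for all $t\in\R$ and $i\neq j$,
\[
\Big\|f(t)-\sum_jF_j[a_j(t),v_j]\Big\|\le C\Big(\frac{\log\lambda}{\lambda}\Big)^{1/2},\qquad
|a_i(t)-a_j(t)|\ge\frac{\lambda+|t|}{C}.
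\]
\end{corollary}

The main tool for Theorem \ref{ThmB} is a statement about arbitrary solutions.

\begin{theorem}\label{Thm2}
Let $v_1,\dots,v_N\in\R^3$ be distinct, let $c_j,M_j\in\R$ and $\eta>0$, and let $f$ be a solution with density $\rho$. For each $t\ge2$ one can choose $b(t)\in\R^N$ so that the polyhedra
\[
D_j(t)=\{x:\ell_j(x)>\ell_i(x)\text{ for all }i\ne j\},\qquad
\ell_j(x)=v_j\cdot x-t\big(c_j-2\eta b_j(t)\big),
\]
satisfy
\begin{equation}\label{cells}
b_j(t)=\int_{D_j(t)}\rho\,dx-M_j,\qquad
\iint_{D_i(t)\times D_j(t)}\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy\le\frac Ct\quad(i\ne j),
\end{equation}
and so that $\Pi(t)=\sum_j\int_{D_j(t)\times\R^3}(v_j\cdot v-c_j)f\,dz+\eta|b(t)|^2$ satisfies
\begin{equation}\label{mono}
\Pi(t)\ge\Pi(T)-C\frac{\log T}{T}\qquad(t\ge T\ge2).
\end{equation}
The constant $C$ depends only on $\eta$, the $v_j$, and upper bounds for the mass, the energy and the supremum of $f$.
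\end{theorem}

Its proof has a consequence for data of any size.

\begin{corollary}\label{hubble}
For every solution, the measures $t^3\rho_f(t,tw)\,dw$ converge weakly, as $t\to+\infty$, to a measure on $\R^3$ with the same total mass.
\end{corollary}

\section{Functional setting}

The energy is $H(f)=\frac12\int|v|^2f\,dz-\frac1{8\pi}\|\nabla U_f\|_{L^2}^2$. We use the Cauchy theory in the following form.

\begin{proposition}\label{cauchy}
Each datum in $\X$ gives a unique bounded weak solution of \eqref{VP}, defined for all $t\in\R$, whose support is bounded on bounded time intervals. The field $\nabla U_f$ is continuous, and log-Lipschitz in $x$. The characteristic flow consists of measure-preserving homeomorphisms and transports $f$. The energy is conserved. If a sequence of data with uniformly bounded suprema and supports converges weakly-$*$, then the fields and the flows converge locally uniformly.
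\end{proposition}

\begin{proof}
The bound on the support in \cite{Pf} (see also \cite{Re}) depends only on the supremum and the support of the datum. It makes the fields equicontinuous, which gives existence and conservation of energy by regularization. Uniqueness for bounded densities is in \cite{Lo}. The last assertion follows from the same compactness and from uniqueness.
\end{proof}

We also recall from \cite{Re} the inequality
\begin{equation}\label{53}
\|\rho_f\|_{L^{5/3}}\le C\|f\|_{L^\infty}^{2/5}\Big(\int|v|^2f\,dz\Big)^{3/5}.
\end{equation}
It implies that, along a solution, the kinetic energy and $\|\rho_f\|_{L^{5/3}}$ are bounded in terms of the mass, the energy and the supremum.

In this section and the next we fix a galaxy $F=\Phi(h)$ and a number $\Lambda\ge\sup F$. Constants depend only on them. We write $U=U_F$, $\rho=\rho_F$, $r=|x|$ and $K=\{h\le E/2\}$. After changing $\Phi$ below $\min U$, we may assume that $\Phi(-\infty)=+\infty$. For $s>0$ let $e(s)<E$ be defined by $\Phi(e(s))=s$, so that $\{F>s\}=\{h<e(s)\}$. Then $\rho=P(U)$, where
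\begin{equation}\label{P}
P(u)=\int\Phi\big(\tfrac12|v|^2+u\big)\,dv=\frac{8\sqrt2\,\pi}{3}\int_0^\infty(e(s)-u)_+^{3/2}\,ds .
\end{equation}
The function $P$ is $C^1$ and nonincreasing. So $\rho$ is $C^1$ and nonincreasing in $r$, $U$ is $C^2$, and
\begin{equation}\label{U}
U''+\frac2rU'=4\pi\rho,\qquad U'>0,\qquad \frac{U'}r\ge\frac{4\pi}3\rho\qquad(r>0).
\end{equation}
We put $W=-P'(U)\ge0$. The velocity sections of $\{F>s\}$ are balls, and $\int|F(x-a,v)-F(x,v)|\,dv=|\rho(x-a)-\rho(x)|$. Therefore
\begin{equation}\label{shift}
\|F[a,u]-F\|\le C(|a|+|u|)\qquad(|u|\le1).
\end{equation}

For $f\in\X$ with $f\le\Lambda$, let $\chi_s=\one_{\{f>s\}}-\one_{\{F>s\}}$ and
\[
\EC(f)=H(f)-\int\!\!\int_0^{f(z)}e(s)\,ds\,dz,\qquad
d(f)=\int_0^\Lambda\!\!\int(h-e(s))\chi_s\,dz\,ds .
\]
The last integrand equals $|h-e(s)|\,|\chi_s|$. Expanding the potential energy gives
\begin{equation}\label{expand}
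\EC(f)-\EC(F)=d(f)-\frac1{8\pi}\|\nabla U_{f-F}\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{dist}
We have $d(f)\le C\|f-F\|$. If $d(f)\le1$, then
\[
\int_{\R^6\setminus K}(1+|v|^2)f\,dz\le Cd(f),\qquad
\|\rho_{|f-F|\one_K}\|_{L^2}+\|f-F\|+\|U_{f-F}\|_{L^\infty}\le Cd(f)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $|f-F|=\int_0^\Lambda|\chi_s|\,ds$ and $|h-e(s)|\le C(1+|v|^2)$. Outside $K$, $F=0$ and $h-e(s)\ge h-E\ge(1+|v|^2)/C$. This proves the first two bounds.

Fix $x$ and $s$. The set $\{|v|\le R:|h-e(s)|\le\tau\}$ has measure at most $8\pi R\tau$. Hence
\[
\int|h-e(s)|\,|\chi_s|\one_K\,dv\ge\frac1C\Big(\int|\chi_s|\one_K\,dv\Big)^2 .
\]
Integrating in $x$ and $s$, and using the Cauchy--Schwarz inequality in $s$, gives the $L^2$ bound. The bound on $\|f-F\|$ follows because $K$ is compact. Applying \eqref{53} to the part of $f$ outside $K$, we see that $\rho_{f-F}$ is $O(d(f)^{1/2})$ in $L^1\cap L^{5/3}$. This bounds $U_{f-F}$.
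\end{proof}

The rest of the section shows that the negative term in \eqref{expand} can be absorbed. Inequalities of this kind are known \cite{An,GL,LMR,Le}, and the argument for Lemma \ref{radial} is that of \cite{LMR} when $n=3/2$. We give proofs in order to have the exact form that we need.

\begin{lemma}\label{radial}
Let $U(0)<e\le E$ and $3/2\le n<3$. Put $\varrho=(e-U)_+^n$ and $w=n(e-U)_+^{n-1}$. If $\psi$ is radial and $C^1$, and $p$ is its mean with respect to $w\,dx$, then
\[
\int w(\psi-p)^2\,dx\le\frac{3n}{2n+3}\int_{\{U<e\}}\frac{\varrho}{4\pi\rho}|\nabla\psi|^2\,dx .
\]
\end{lemma}

\begin{proof}
On the ball $\{U<e\}$ we use the variable $\sigma$ given by $d\sigma=wr^2dr$. The function $y=r^3\varrho$ is positive for $r>0$, and $y_\sigma=3(e-U)/n-rU'$. By \eqref{U},
\[
y_{\sigma\sigma}=-Vy,\qquad V=\frac{4\pi\rho+(3/n-1)U'/r}{wr^4\varrho}\ge\frac{2n+3}{3n}\,\frac{4\pi\rho}{wr^4\varrho}.
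\]
For compactly supported $B$ we have $\int(B_\sigma^2-VB^2)\,d\sigma=\int y^2(B/y)_\sigma^2\,d\sigma\ge0$. So $\int VB^2\le\int B_\sigma^2$ on $H^1_0$. Take $B=\int_0^\sigma(\psi-p)$, which vanishes at both ends. Then
\[
\int B_\sigma^2=-\int B\psi_\sigma\le\Big(\int B_\sigma^2\Big)^{1/2}\Big(\int\frac{\psi_\sigma^2}V\Big)^{1/2}.
\]
Thus $\int(\psi-p)^2d\sigma\le\int V^{-1}\psi_\sigma^2\,d\sigma$, and we substitute $\psi_\sigma=\psi'/(wr^2)$.
\end{proof}

\begin{lemma}\label{nonradial}
There is $\theta<1$ such that $4\pi\int W\psi^2\le\theta\|\nabla\psi\|_{L^2}^2$ for every $\psi\in\dot H^1(\R^3)$ which has zero mean on the spheres $\{r=\mathrm{const}\}$ and is orthogonal in $\dot H^1$ to $\partial_1U,\partial_2U,\partial_3U$.
\end{lemma}

\begin{proof}
The positive function $y=U'$ solves $-y''-2y'/r+2y/r^2=4\pi Wy$. Let $\nabla_S$ be the gradient on the unit sphere. Then
\[
\int(|\nabla\psi|^2-4\pi W\psi^2)\,dx\ge\int y^2|\partial_r(\psi/y)|^2\,dx+\int\frac{|\nabla_S\psi|^2-2\psi^2}{r^2}\,dx .
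\]
Indeed, equality holds on $C_c^\infty(\R^3\setminus\{0\})$, and the inequality extends to $\dot H^1$ by density and Fatou's lemma. If the spherical means vanish, both terms on the right are nonnegative. They vanish together only if $\psi$ is $y(r)$ times a spherical harmonic of degree one, that is, a combination of the $\partial_iU$. So the left side is positive for every nonzero $\psi$ as in the statement. The form $\int W\psi^2$ is compact on $\dot H^1$, so it attains its maximum on the unit ball of this closed subspace. The lemma follows.
\end{proof}

\begin{proposition}\label{coercive}
There are $d_0,c,C>0$ with the following property. Let $f\in\X$ satisfy $f\le\Lambda$ and $d(f)\le d_0$, and put $m=\int(f-F)\,dz$. Assume that either
\begin{enumerate}
\item[(i)] $f$ is equimeasurable with $F$, or
\item[(ii)] $F=(E-h)_+^k$ with $0<k<3/2$.
\end{enumerate}
Then there is $a\in\R^3$ with $|a|\le1$ and
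\[
c\,d(f[-a,0])\le\EC(f)-\EC(F)+Cm^2 .
\]
In case (i) the right side equals $H(f)-H(F)$.
\end{proposition}

\begin{proof}
The map $a\mapsto\int\rho_f(x)\nabla U(x-a)\,dx$ is $O(d_0^{1/2})$-close in $C^1$ to the same map for $F$. The latter vanishes at $0$ and has derivative $-\frac{4\pi}3\int\rho^2\cdot\mathrm{Id}$ there. So the former has a zero $a=O(d_0^{1/2})$. We replace $f$ by $f[-a,0]$. By Lemma \ref{dist} and \eqref{shift}, $d=d(f)$ is still as small as we wish. Now $\psi=U_{f-F}$ is orthogonal to the $\partial_iU$ in $\dot H^1$, and $\|\psi\|_{L^\infty}\le Cd^{1/2}$. Set $Q=\frac1{8\pi}\|\nabla\psi\|_{L^2}^2$.

Let $w_s=4\sqrt2\,\pi(e(s)-U)_+^{1/2}$, so that $\int_0^\Lambda w_s\,ds=W$. In case (i), let $p(s)$ be the mean of $\psi$ for $w_s\,dx$, or $0$ if $w_s\equiv0$. In case (ii), let $p(s)$ be the mean of $\psi$ for $W\,dx$, which does not depend on $s$. We claim that, for some fixed $\theta<1$,
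\begin{equation}\label{linear}
\frac12\int_0^\Lambda\!\!\int w_s(\psi-p(s))^2\,dx\,ds\le\theta Q .
\end{equation}
Both sides split between the spherical average of $\psi$ and the remainder. Lemma \ref{nonradial} handles the remainder. For the average, in case (i) we apply Lemma \ref{radial} with $n=3/2$ and $e=e(s)$, and integrate in $s$ using \eqref{P}. In case (ii) we apply it once, with $n=k+3/2$ and $e=E$, since then $(\rho,W)$ is a constant multiple of $(\varrho,w)$.

Fix $s$ and $x$, and let $q=\psi(x)-p(s)$. Since $\chi_s$ has the sign of $h-e(s)$, the quantity $-(h-e(s)+q)\chi_s$ can be positive only when $h$ lies between $e(s)$ and $e(s)-q$. As $dv=4\sqrt2\,\pi(h-U)^{1/2}dh$ on radial functions,
\[
-\int(h-e(s)+q)\chi_s\,dv\le2\sqrt2\,\pi q^2(e(s)-U+|q|)_+^{1/2}\le\tfrac12w_sq^2+Cd^{5/4}\one_{\{U\le E/2\}} .
\]
We integrate in $x$ and $s$, and use $2Q=-\int\psi(f-F)\,dz$ and \eqref{linear}. This gives
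\[
2Q\le d+\theta Q+Cd^{5/4}+\Big|\int_0^\Lambda p(s)\int\chi_s\,dz\,ds\Big| .
\]
The last term is zero in case (i), and at most $Cd^{1/2}|m|$ in case (ii). By \eqref{expand},
\[
\EC(f)-\EC(F)=d-Q\ge\frac{1-\theta}{2-\theta}\,d-Cd^{5/4}-Cd^{1/2}|m| .
\]
The proposition follows for small $d_0$.
\end{proof}

\section{Asymptotically quasiperiodic solutions}

This section carries out the integration from infinity of \cite{Sca} for the flow $\varphi^t$ of $h$. We need it on all of $K$, including the centre and the radial and circular orbits, where action-angle coordinates degenerate. We therefore work in Cartesian coordinates.

\begin{lemma}\label{shear}
On $K$ we have $|D\varphi^t|\le C(1+|t|)$ for all $t\in\R$.
\end{lemma}

\begin{proof}
By continuity and reversibility, it suffices to take $t\ge0$ and a point $z$ whose orbit is neither radial nor circular. Along the orbit, $y=x\cdot v$ satisfies $\ddot y=-(4\pi\rho+U'/r)y$, and the coefficient is bounded below on $K$ by a positive constant. So the zeros of $y$ are simple and, by Sturm comparison, have uniformly bounded gaps. The radius is even about each zero. Hence it is periodic, and its period $\tau(z)$ is uniformly bounded. It suffices to prove that $|D\varphi^{n\tau}(z)|\le Cn$ for $n\ge1$.

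The linearized flow preserves the variations in the plane of the orbit and those normal to it. The normal ones solve $\ddot y=-(U'/r)y$. The two coordinates of the orbit in its plane are independent bounded solutions of this equation. Its monodromy matrix $A_0$ therefore has determinant $1$ and trace $2\cos\vartheta$ with $\vartheta$ real. By the Cayley--Hamilton theorem, $A_0^n=s_nA_0-s_{n-1}\mathrm{Id}$, where $s_n=\sin n\vartheta/\sin\vartheta$, extended by continuity. Since $|s_n|\le n$ and $|A_0|\le C$, we get $|A_0^n|\le Cn$.

For planar points $z'$ near $z$ we have $\varphi^{\tau(z')}(z')=\exp(\Theta(z')J)z'$, where $J$ generates the rotations of the plane. The functions $\tau$ and $\Theta$ are $C^1$ by the implicit function theorem. They are invariant under the flow and under rotations. Let $X_h$ be the vector field of $h$. Differentiating at $z$ gives
\[
A_1:=\exp(-\Theta J)D\varphi^\tau(z)=\mathrm{Id}+Jz\otimes d\Theta-X_h(z)\otimes d\tau .
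\]
By the invariance, $(A_1-\mathrm{Id})^2=0$. The flow commutes with rotations, so on planar variations
\[
D\varphi^{n\tau}(z)=\exp(n\Theta J)A_1^n=\exp(n\Theta J)\big(\mathrm{Id}+n(A_1-\mathrm{Id})\big).
\]
Finally $|A_1|=|D\varphi^\tau(z)|\le C$.
\end{proof}

\begin{proposition}\label{orbits}
Let $I=[t_1,T]$ or $I=[t_1,+\infty)$, with $t_1\ge1$. Let $G:I\times\R^3\to\R^3$ be continuous, and put
\[
\omega(t)=R\int_t^{\sup I}\sup_{|x|\le R}|G(\tau,x)|\,d\tau .
\]
Assume that $\omega(t_1)<|E|/2$. Let $Z=(x,\dot x)$ be a solution of $\ddot x=-\nabla U(x)-G(t,x)$ on $I$ which meets $\{h\le E\}$. Then $Z$ stays in $K$, and
\begin{equation}\label{drift}
|h(Z(t))-h(Z(\tau))|\le\omega(t)\qquad(t\le\tau).
\end{equation}
If moreover $I$ is unbounded and $\sup_{|x|\le R}|G|\le At^{-l}$ with $l>2$, there is $z_\infty\in K$ such that $|Z(t)-\varphi^t(z_\infty)|\le C(l)At^{2-l}$.
\end{proposition}

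\begin{proof}
We have $\frac d{dt}h(Z)=-\dot x\cdot G$. While $Z$ is in $K$, its energy varies by less than $|E|/2$, so $Z$ cannot reach $\partial K$. This proves the first part. For the second, we use
\[
\frac d{d\tau}\varphi^{t-\tau}(Z(\tau))=-D\varphi^{t-\tau}(Z(\tau))\big(0,G(\tau,x(\tau))\big).
\]
By Lemma \ref{shear}, the right side has norm at most $CA(1+|\tau-t|)\tau^{-l}$. With $t=0$, this shows that $z_\infty=\lim\varphi^{-\tau}(Z(\tau))$ exists. Then $\varphi^{t-\tau}(Z(\tau))\to\varphi^t(z_\infty)$ for each $t$, and integration over $[t,+\infty)$ gives the estimate.
\end{proof}

\section{Proof of Theorem \ref{ThmA} assuming Theorem \ref{Thm1}}

We solve backwards from a time $T$ and let $T\to+\infty$, as in \cite{Me,Ma}. The final positions and velocities are selected by a topological argument, as in \cite{CMM}.

By \eqref{HA} and homogeneity, $t^2D\A(a(t)+y)$ converges to a constant matrix $B$, uniformly for $|y|\le1$. Since $3\alpha<7\alpha-2$, we can fix $q\in(3\alpha,7\alpha-2)$ such that
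\[
L=q\,\mathrm{Id}+\begin{pmatrix}0&\mathrm{Id}\\B&\mathrm{Id}\end{pmatrix}
\]
has no eigenvalue on the imaginary axis. Write $Y=Y_++Y_-$ for the splitting of $\R^{6N}$ according to the sign of the real parts of the eigenvalues. Choose scalar products on the two subspaces such that $\pm\langle LY_\pm,Y_\pm\rangle\ge2\kappa|Y_\pm|^2$ with $\kappa>0$. Let $\mathcal B=\{|Y_+|\le1,\ |Y_-|\le1\}$.

Take $t_0$ large and $T>t_0$. For a solution as in \eqref{final}, set
\[
y=\xi-a,\qquad Y=t^q(y,t\dot y).
\]
Choosing the $(x_j,u_j)$ amounts to choosing $Y(T)$. We take $Y_+(T)=0$ and $Y_-(T)=\zeta$, with $|\zeta|\le1$. Let $t(\zeta)$ be the least $t\ge t_0$ such that $Y\in\mathcal B$ on $[t,T]$. On $[t(\zeta),T]$ we have $|y|+t|\dot y|\le Ct^{-q}$, so $\xi$ satisfies \eqref{sep} with $c_0/2$. By Theorem \ref{Thm1},
\[
t\dot Y=LY+o(1)+O(t^{q+2-7\alpha}),
\]
uniformly in $T$ and $\zeta$. For large $t_0$, both components of the error have norm at most $\kappa$. Hence $\frac d{dt}|Y_+|^2>0$ where $|Y_+|=1$, and $\frac d{dt}|Y_-|^2<0$ where $|Y_-|=1$. Going backwards, $Y$ cannot reach the first face, and it crosses the second transversally as soon as it reaches it.

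Suppose that $t(\zeta)>t_0$ for every $\zeta$. By Proposition \ref{cauchy}, $Y$ depends continuously on $\zeta$. By transversality, $\zeta\mapsto Y_-(t(\zeta))$ is then a continuous retraction of a closed ball onto its boundary, which is impossible. (If the negative subspace is trivial, there is no exit at all.) So there is a solution $f^T$ satisfying \eqref{est1}, \eqref{est2} and
\begin{equation}\label{shadow}
|\xi-a|+t|\dot\xi-\dot a|\le Ct^{-q}\qquad\text{on }[t_0,T].
\end{equation}

For large $t_0$, \eqref{est2} shows that $g_j^T$ is supported in $K_j$. Thus the functions $f^T_j(t_0)$ have uniformly bounded supports, and their sum is at most $\max_j\sup F_j$. Along a sequence $T\to+\infty$ they converge weakly-$*$ to functions $f_j(t_0)$. Let $f=\sum f_j$ be the solution with this datum. By Proposition \ref{cauchy}, $f_j^T(t)\to f_j(t)$ weakly-$*$ for each $t$, the centres converge in $C^2_{\rm loc}$, and the fields $G_j$ converge locally uniformly. So \eqref{est1}, \eqref{est2} and \eqref{shadow} hold for $f$ on $[t_0,+\infty)$.

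By \eqref{est2}, $\|g_j(\tau)-F_j\|_{L^\infty}\to0$. Let $Z(\tau;t,z)$ denote the characteristic flow. Then $f_j(t,\cdot)$ is the uniform limit, as $\tau\to+\infty$, of the continuous functions $F_j[\xi_j(\tau),\dot\xi_j(\tau)](Z(\tau;t,\cdot))$. Hence $f$ is continuous. By \eqref{shadow}, \eqref{shift} and $q>3\alpha$, we may replace $\xi$ by $a$ both in the uniform convergence and in the $L^1$ estimate.

Finally let $\alpha=1$. On any star, some $f_j$ is a positive constant. In the frame of $\xi_j$, this star lies in $\{h_j<E_j\}$ at large times, because $g_j\to F_j$ uniformly. Proposition \ref{orbits} with $l=5/2$ and \eqref{shadow} give \eqref{stars}. In this case $B=0$, and the term $o(1)$ above is $O(1/t)$ with a constant depending only on $c_0$ and the masses. This gives the stated uniformity of $t_0$ and $C$.\qed

\section{Proof of Theorem \ref{Thm1}}

\subsection{Outline of the proof}

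Define the continuous nonincreasing function
\[
\omega(t)=R\int_t^T\max_j\sup_{|x|\le R}|G_j(\tau,x)|\,d\tau .
\]
We fix a small $\omega_0>0$, depending only on the galaxies, and work on the largest interval $[t_2,T]\subset[t_1,T]$ on which $\omega\le\omega_0$. There the stars are confined, so Proposition \ref{coercive} bounds the deformation of the galaxies by their excess of internal energy. This excess is the work of the tides. Estimating it will give $\omega\le Ct^{3/2-3\alpha}$, and hence $t_2=t_1$.

\subsection{Confinement}

We have $g_j(T)=\Phi_j(h_j)$. Applying \eqref{drift} to the characteristics of $g_j$, we get
\begin{equation}\label{sandwich}
\Phi_j(h_j+\omega(t))\le g_j(t)\le\Phi_j(h_j-\omega(t)).
\end{equation}
On characteristics that never meet $\{h_j\le E_j\}$, the first two terms are zero, so \eqref{sandwich} holds everywhere. In particular $g_j$ is supported in $K_j$. Put $\sigma_j=\rho_{g_j}-\rho_{F_j}$. Since the function $P$ in \eqref{P} is locally Lipschitz, \eqref{sandwich} gives
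\begin{equation}\label{sup}
\|\sigma_j\|_{L^\infty}+\|g_j-F_j\|\le C\omega .
\end{equation}
By conservation of mass and the choice of frame,
\begin{equation}\label{moments}
\int\sigma_j\,dx=0,\qquad\int x\sigma_j\,dx=0,\qquad\int vg_j\,dz=0 .
\end{equation}

The function $g_j$ is equimeasurable with $F_j$. For small $\omega_0$, Lemma \ref{dist} and \eqref{sup} allow us to apply Proposition \ref{coercive}(i). It shows that $\Delta_j:=H(g_j)-H(F_j)\ge0$. Together with Lemma \ref{dist}, it gives $|p|\le1$ such that $\tilde g=g_j[-p,0]$ satisfies
\[
\|\tilde g-F_j\|_{L^1}+\|\rho_{\tilde g}-\rho_{F_j}\|_{L^2}\le C\Delta_j^{1/2}.
\]
For the $L^2$ bound, note that the part of $\tilde g$ outside $K_j$ has bounded density and mass $O(\Delta_j)$. The centre of mass of $\tilde g$ is $-p$ and its support is bounded, so $|p|\le C\Delta_j^{1/2}$. Since $\rho_{F_j}$ is Lipschitz and \eqref{shift} holds, we can remove the translation:
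\begin{equation}\label{D}
D(t):=\sum_j\big(\|g_j-F_j\|_{L^1}+\|\sigma_j\|_{L^2}\big)\le C\Big(\sum_j\Delta_j\Big)^{1/2}.
\end{equation}

\subsection{Work of the tides}

Let $r_{ij}=|\xi_i-\xi_j|$. For large $t_*$ we have $r_{ij}\ge4R$. Let $\mathcal K$ be $|x|^{-1}$ or one of its first derivatives. It is harmonic away from the origin, so the mean value property gives
\[
\iint\rho_{F_i}(x)\rho_{F_j}(y)\mathcal K(\xi_i-\xi_j+x-y)\,dx\,dy=M_iM_j\mathcal K(\xi_i-\xi_j).
\]
Write $\rho_{g_i}\otimes\rho_{g_j}=\rho_{F_i}\otimes\rho_{F_j}+\sigma_i\otimes\rho_{g_j}+\rho_{F_i}\otimes\sigma_j$. By \eqref{moments} and Taylor's formula, the last two terms contribute at most $CD\sup_{|x|\ge r_{ij}/2}|\nabla^2\mathcal K|$ to the same integral. A galaxy exerts no net force on itself. We therefore obtain
\begin{gather}
M_j\big(\ddot\xi_j-\A_j(\xi)\big)=\sum_{i\ne j}\mathcal R_{ij},\qquad
\mathcal R_{ij}=-\mathcal R_{ji},\qquad|\mathcal R_{ij}|\le Cr_{ij}^{-4}D,\label{force}\\
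H(f)=\sum_jH(g_j)+H_N+O(t^{-3\alpha}D),\label{energy}
\end{gather}
where $H_N=\frac12\sum_jM_j|\dot\xi_j|^2-\sum_{i<j}M_iM_j/r_{ij}$. By \eqref{force} and \eqref{sep},
\[
|\dot H_N|=\Big|\sum_{i<j}\mathcal R_{ij}\cdot(\dot\xi_j-\dot\xi_i)\Big|\le Ct^{-1-3\alpha}D .
\]
The energy $H(f)$ is constant and $g_j(T)=F_j$. So \eqref{D} and \eqref{energy} give
\[
D(t)^2\le Ct^{-3\alpha}D(t)+C\int_t^T\tau^{-1-3\alpha}D(\tau)\,d\tau\le Ct^{-3\alpha}\sup_{[t,T]}D .
\]
The last expression is nonincreasing in $t$, so it also bounds $\sup_{[t,T]}D^2$. Hence
\begin{equation}\label{Dfinal}
D(t)\le Ct^{-3\alpha}.
\end{equation}

\subsection{Decay of the perturbing field}

We have
\[
G_j(t,x)=\nabla U_{g_j-F_j}(x)+\Big(\nabla U_{f-f_j}(x+\xi_j)-\frac1{M_j}\int\rho_{g_j}(y)\nabla U_{f-f_j}(y+\xi_j)\,dy\Big).
\]
The bracket is $O(t^{-3\alpha})$ for $|x|\le R$, since $\nabla^2U_{f-f_j}=O(t^{-3\alpha})$ on the ball of radius $R$ about $\xi_j$. Splitting the convolution at distance $s$ bounds the first term by $C(s\|\sigma_j\|_{L^\infty}+s^{-1/2}\|\sigma_j\|_{L^2})$. Optimizing in $s$ gives $C\|\sigma_j\|_{L^2}^{2/3}\|\sigma_j\|_{L^\infty}^{1/3}$. By \eqref{sup} and \eqref{Dfinal},
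\begin{equation}\label{G}
\sup_{|x|\le R}|G_j|\le Ct^{-2\alpha}\omega(t)^{1/3}+Ct^{-3\alpha}.
\end{equation}
Since $2\alpha>1$ and $\omega$ is nonincreasing, integration yields $\omega\le Ct^{1-2\alpha}\omega^{1/3}+Ct^{1-3\alpha}$. By Young's inequality,
\[
\omega(t)\le Ct^{\frac32-3\alpha}\le Ct_*^{-1/2}.
\]
For large $t_*$ this is less than $\omega_0$, so $t_2=t_1$. Now \eqref{est1} follows from \eqref{Dfinal}, \eqref{force} and \eqref{G}, and \eqref{est2} follows from \eqref{sandwich}.\qed

\section{Proof of Theorem \ref{ThmB} assuming Theorem \ref{Thm2}}

The scheme is that of Martel, Merle and Tsai \cite{MMT} for Schr\"odinger equations with a local nonlinearity. We combine the energy with localized momenta, and we vary the speeds of the interfaces to control the transfer of mass. Let $\EC_j$ and $d_j$ be the functionals of Section 3 for $F_j$. Here $e(s)=E_j-s^{1/k}$, so
\[
\EC_j(g)=H(g)+\frac k{k+1}\int g^{1+1/k}\,dz-E_j\int g\,dz .
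\]

\emph{The cells.} For $\beta\in[-\beta_0,\beta_0]^N$, we apply Theorem \ref{Thm2} with the masses $M_j$ and with
\[
c_j=\tfrac12|v_j|^2-E_j+\beta_j .
\]
We mark the resulting objects with a superscript $\beta$. For $\varepsilon_0\le1$, the mass and the energy of $f$ are bounded above by constants, so $b^\beta$ is bounded. At $x=tv_j$,
\[
t^{-1}(\ell_j-\ell_i)=\tfrac12|v_i-v_j|^2+E_j-E_i+O(\beta_0+\eta).
\]
By \eqref{HB}, we can fix $\beta_0,\eta,\gamma>0$ so small that $D_j^\beta(t)$ always contains the ball $B_j(t)=\{|x-tv_j|\le3\gamma t\}$. We require $\gamma T_0\ge4R+1$ and $\varepsilon_0\le\gamma/2$.

Let $g_j^\beta(t,x,v)=\one_{D_j^\beta(t)}(x)f(t,x,v+v_j)$. Expanding $|v-v_j|^2$, we find
\begin{multline*}
\sum_j\EC_j(g_j^\beta)+\beta\cdot b^\beta-\eta|b^\beta|^2
=H(f)+\frac k{k+1}\int f^{1+1/k}\,dz-\sum_j\beta_jM_j\\
-\Pi^\beta+\sum_{i<j}\iint_{D_i^\beta\times D_j^\beta}\frac{\rho_f(x)\rho_f(y)}{|x-y|}\,dx\,dy .
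\end{multline*}
The first three terms on the right are constant in time. At time $T$ we have $|b^\beta|\le C\varepsilon$. We also have $\EC_j(g_j^\beta)-\EC_j(F_j)\le C\varepsilon$ at that time, by \eqref{expand} and Lemma \ref{dist}. So \eqref{cells} and \eqref{mono} give, for all $t\ge T$ and all $\beta$,
\begin{equation}\label{key}
\sum_j\big(\EC_j(g_j^\beta(t))-\EC_j(F_j)\big)+\beta\cdot b^\beta(t)-\eta|b^\beta(t)|^2\le C\delta .
\end{equation}

\emph{The shapes.} Let $\varepsilon_1>0$ be a small constant. Call a time $t\ge T$ \emph{good} if there are points $p_j$ with
\[
|p_j-tv_j|\le2\gamma t,\qquad\Big\|f(t)-\sum_jF_j[p_j,v_j]\Big\|\le\varepsilon_1 .
\]
Fix a good time. Then $g_j^\beta$ is within $C\varepsilon_1$ of $F_j[p_j,0]$, and $|b^\beta|\le C\varepsilon_1$. By Proposition \ref{coercive}(ii) and \eqref{key}, there are points $a_j^\beta$ with $|a_j^\beta-p_j|\le1$ such that $d^\beta=\sum_jd_j(g_j^\beta[-a_j^\beta,0])$ satisfies
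\begin{equation}\label{key2}
c\,d^\beta+\beta\cdot b^\beta\le C\delta+C|b^\beta|^2 .
\end{equation}
Taking $\beta=0$ gives $d^0\le C(\delta+|b^0|^2)$. By Lemma \ref{dist}, the mass outside $\bigcup_jB_j(t)$ is at most $Cd^0$. All the partitions agree on these balls, so $|b^\beta-b^0|\le Cd^0$.

Now take $\beta_j=\beta_0\operatorname{sgn}b_j^0$ in \eqref{key2}. We obtain $\beta_0|b^0|\le C(\delta+|b^0|^2)$. If $\varepsilon_1$ is small, the quadratic term is absorbed. Therefore $|b^0|\le C\delta$ and $d^0\le C\delta$. By Lemma \ref{dist}, \eqref{B1} holds at every good time, with $a_j(t)=a_j^0$. At $t=T$ we may take $a_j(T)=x_j$.

\emph{The centres.} Suppose that all times in $[T,t_1)$ are good. Let $t\le t'\le t+1$ belong to this interval, and let $\zeta$ be a fixed $C^1$ function supported in $\{|x|\le4R\}$. Put $\zeta_\tau(x)=\zeta(x-a_j(t)-(\tau-t)v_j)$, which is supported in $B_j(\tau)$ for $t\le\tau\le t'$. Since $\int vF_j\,dv=0$, \eqref{B1} gives
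\[
\frac d{d\tau}\int\zeta_\tau f(\tau)\,dz=\int(v-v_j)\cdot\nabla\zeta_\tau\,f(\tau)\,dz=O(\delta^{1/2}).
\]
Let $y=a_j(t')-a_j(t)-(t'-t)v_j$. Using \eqref{B1} at $t$ and $t'$, we deduce that
\[
\int\big(\zeta(x+y)-\zeta(x)\big)\rho_{F_j}(x)\,dx=O(\delta^{1/2}).
\]
The choice $\zeta=\rho_{F_j}$ shows that $|y|\le2R$ when $\delta$ is small. Choosing next $\zeta$ equal to a coordinate function on $\{|x|\le3R\}$ gives $|y|\le C\delta^{1/2}$. Summing over unit intervals proves \eqref{B2} on $[T,t_1)$.

For small $\varepsilon_0$ and large $T_0$, \eqref{B1} and \eqref{B2} imply the two conditions for a good time with $\gamma$ and $\varepsilon_1/2$ in place of $2\gamma$ and $\varepsilon_1$. These stronger conditions also hold at $T$. The map $t\mapsto f(t)$ is continuous for $\|\cdot\|$, so all times near $t_1$ are good. Hence every $t\ge T$ is good, and the theorem is proved.\qed

\begin{proof}[Proof of Corollary \ref{flyby}]
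For some $c>0$ we have $|\lambda(y_i-y_j)+t(v_i-v_j)|\ge2c(\lambda+|t|)$. As long as the mutual distances of $a^\lambda$ exceed $c(\lambda+|t|)$, integration of \eqref{Nbody} gives $|\dot a_j^\lambda-v_j|\le C/\lambda$. By continuity, both bounds hold for all $t\in\R$ when $\lambda$ is large.

Fix $\mu\ge1$ with $\max_j|y_j|\le\varepsilon_0\mu/2$, and put $T=\mu\lambda$. The reversed orbit $\tau\mapsto a^\lambda(T+\lambda-\tau)$ is hyperbolic. It satisfies \eqref{sep} for $\tau\ge\lambda$, with $c_0$ independent of $\lambda$. Theorem \ref{ThmA} and the reversibility of \eqref{VP} give a negative $N$-galaxy solution $f\le\Lambda$ with
\[
\Big\|f(t)-\sum_jF_j[a_j^\lambda(t),\dot a_j^\lambda(t)]\Big\|\le C(T+\lambda-t)^{-3}\qquad(t\le T).
\]
The weight in the norm is harmless, because velocities are bounded on the support. By \eqref{shift}, replacing $\dot a_j^\lambda$ by $v_j$ costs $C/\lambda$. This proves the claim for $t\le T$. At time $T$ the hypotheses of Theorem \ref{ThmB} hold with $\varepsilon\le C/\lambda$. That theorem, and the bound $|a_j(t)-tv_j|\le\gamma t$ from its proof, give the claim for $t\ge T$.
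\end{proof}

\section{Proof of Theorem \ref{Thm2}}

Convex functions of $x/t$, built by maximizing over cluster decompositions, were introduced in $N$-body scattering by Graf \cite{Gr} and used for classical particles by Derezi\'nski \cite{De}. We maximize over partitions of a continuum of stars. The additional ingredient is a convex function of the masses of the parts, which keeps the interfaces away from concentrations of mass.

\emph{The optimal partition.} Label the stars by their state $z$ at time $0$. Let $X(t,z)$ be their positions and let $d\mu=f(0,z)\,dz$. For a measurable partition $S=(S_1,\dots,S_N)$ of the labels, set
\[
\Gamma_S(t)=\sum_j\int_{S_j}\big(v_j\cdot X(t)-c_jt\big)\,d\mu+\eta t\sum_j(\mu(S_j)-M_j)^2,\qquad
\Gamma(t)=\sup_S\Gamma_S(t).
\]
The functions $\Gamma_S$ are $C^2$ and are locally Lipschitz uniformly in $S$. So $\Gamma$ is continuous.

Fix $t\ge2$. Using $m^2=\max_b(2bm-b^2)$ and exchanging the suprema, we get
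\[
\Gamma(t)=\sup_{b\in\R^N}\Big\{\int\max_j\big(v_j\cdot x-t(c_j-2\eta b_j)\big)\rho(t,x)\,dx-\eta t\sum_j(2b_jM_j+b_j^2)\Big\}.
\]
The expression in braces is continuous and tends to $-\infty$ as $|b|\to\infty$. Let $b(t)$ be a maximum point, and let $S_j(t)=\{z:X(t,z)\in D_j(t)\}$. The $v_j$ are distinct, so these sets form a partition up to a null set. The pair $(S(t),b(t))$ is a joint maximizer. In particular $b(t)$ is optimal for this partition, which means that $b_j(t)=\mu(S_j(t))-M_j$. It follows that, for $S=S(t)$,
\begin{equation}\label{touch}
\Gamma_S(t)=\Gamma(t),\qquad\Gamma_S'(t)=\Pi(t).
\end{equation}

\emph{Mass near an interface.} Let $i\ne j$ and $s>0$. Let $m$ be the mass of the set $\{x\in D_i(t):\ell_i(x)-\ell_j(x)\le s\}$. Move the corresponding labels from $S_i$ to $S_j$. The sum of squares in $\Gamma_S$ changes by $2m(b_j-b_i)+2m^2$. Hence $\Gamma_S(t)$ changes by the integral of $(\ell_j-\ell_i)\rho$ over this set, plus $2\eta tm^2$. This is at least $-sm+2\eta tm^2$, and by maximality it is not positive. Therefore
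\[
m\le\frac s{2\eta t}.
\]
For $x\in D_i$ and $y\in D_j$, the positive numbers $(\ell_i-\ell_j)(x)$ and $(\ell_j-\ell_i)(y)$ have sum $(v_i-v_j)\cdot(x-y)$. So each is at most $C|x-y|$, and for all $r>0$,
\begin{equation}\label{pairs}
\iint_{D_i\times D_j}\one_{\{|x-y|\le r\}}\rho(x)\rho(y)\,dx\,dy\le C\frac{r^2}{t^2}.
\end{equation}
Summing over dyadic $r\le t$, and bounding the pairs with $|x-y|\ge t$ by means of the total mass, proves the inequality in \eqref{cells}.

For the kernel $|x-y|^{-2}$, each dyadic scale between $t^{-5}$ and $t$ contributes $O(t^{-2})$ by \eqref{pairs}. The pairs with $|x-y|\ge t$ also contribute $O(t^{-2})$. By Young's inequality, those with $|x-y|\le t^{-5}$ contribute at most
\[
\|\rho\|_{L^{5/3}}^2\,\big\||x|^{-2}\big\|_{L^{5/4}(|x|\le t^{-5})}\le Ct^{-2}.
\]
Altogether,
\begin{equation}\label{cross}
\iint_{D_i\times D_j}\frac{\rho(x)\rho(y)}{|x-y|^2}\,dx\,dy\le C\frac{\log t}{t^2}.
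\end{equation}

\emph{Convexity.} The forces inside a cell cancel by antisymmetry. So for $S=S(t)$, \eqref{cross} gives
\[
\Gamma_S''(t)=-\sum_jv_j\cdot\int_{D_j(t)}\rho\nabla U_f\,dx\ge-C_1\frac{\log t}{t^2}.
\]
Choose $\Psi$ with $\Psi'(t)=-C_1(1+\log t)/t$, so that $\Psi''(t)=C_1t^{-2}\log t$. At each $t$, the continuous function $\Gamma+\Psi$ is touched from below by the $C^2$ function $\Gamma_{S(t)}+\Psi$, whose second derivative at $t$ is nonnegative. Consequently, for $\epsilon>0$, the sum of $\Gamma+\Psi+\epsilon t^2$ and an affine function has no interior local maximum. Letting $\epsilon\to0$, we conclude that $\Gamma+\Psi$ is convex.

By \eqref{touch}, $\Pi(t)+\Psi'(t)$ is a subgradient of this convex function at $t$. It is therefore nondecreasing, which gives \eqref{mono}.\qed

\begin{proof}[Proof of Corollary \ref{hubble}]
Let $\nu_t=t^3\rho_f(t,tw)\,dw$. It is the image of $\mu$ under $X(t)/t$. Since the kinetic energy is bounded, the second moments of $\nu_t$ are bounded for $t\ge2$.

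Fix a unit vector $u$ and $c\in\R$. We use the construction above with $N=2$, $(v_1,v_2)=(0,u)$, $(c_1,c_2)=(0,c)$ and $M_1=M_2=0$. Then
\[
0\le\frac{\Gamma(t)}t-\int(u\cdot w-c)_+\,d\nu_t\le\eta\,\mu(\R^6)^2 .
\]
The function $\Gamma+\Psi$ is convex and $O(t)$, and $\Psi=o(t)$. So $\Gamma(t)/t$ has a finite limit. Since $\eta$ is arbitrary, $\int(u\cdot w-c)_+\,d\nu_t$ converges as well.

By the moment bound, the family $(\nu_t)$ is tight and these integrals pass to its weak limit points. As $u$ and $c$ vary, they determine all one-dimensional marginals. By the Cram\'er--Wold theorem, there is only one limit point.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{An} V. A. Antonov, \emph{Remarks on the problem of stability in stellar dynamics}, Soviet Astronomy 4 (1961).

\bibitem{BT} J. Binney and S. Tremaine, \emph{Galactic Dynamics}, 2nd ed., Princeton University Press, 2008.

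\bibitem{CdlL} M. Canadell and R. de la Llave, \emph{KAM tori and whiskered invariant tori for non-autonomous systems}, Physica D 310 (2015).

\bibitem{CL} S. Chaturvedi and J. Luk, \emph{Linear and nonlinear phase mixing for the gravitational Vlasov--Poisson system under an external Kepler potential}, arXiv:2409.14626.

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).

\bibitem{De} J. Derezi\'nski, \emph{Large time behavior of classical $N$-body systems}, Comm. Math. Phys. 148 (1992).

\bibitem{FW} A. Fortunati and S. Wiggins, \emph{Persistence of Diophantine flows for quadratic nearly integrable Hamiltonians under slowly decaying aperiodic time dependence}, Regul. Chaotic Dyn. 19 (2014).

\bibitem{Gr} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).

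\bibitem{GL} Y. Guo and Z. Lin, \emph{Unstable and stable galaxy models}, Comm. Math. Phys. 279 (2008).

\bibitem{GR1} Y. Guo and G. Rein, \emph{Stable steady states in stellar dynamics}, Arch. Ration. Mech. Anal. 147 (1999).

\bibitem{GR2} Y. Guo and G. Rein, \emph{Isotropic steady states in galactic dynamics}, Comm. Math. Phys. 219 (2001).

\bibitem{HS} M. Had\v zi\'c and M. Schrecker, \emph{On quantitative linear gravitational relaxation}, arXiv:2505.14856.

\bibitem{JS} J. Jang and J. Seok, \emph{On uniformly rotating binary stars and galaxies}, Arch. Ration. Mech. Anal. 244 (2022).

\bibitem{KMR} J. Krieger, Y. Martel and P. Rapha\"el, \emph{Two-soliton solutions to the three-dimensional gravitational Hartree equation}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{Le} M. Lemou, \emph{Extended rearrangement inequalities and applications to some quantitative stability results}, Comm. Math. Phys. 348 (2016).

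\bibitem{LMR} M. Lemou, F. M\'ehats and P. Rapha\"el, \emph{Orbital stability of spherical galactic models}, Invent. Math. 187 (2012).

\bibitem{LP} P.-L. Lions and B. Perthame, \emph{Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system}, Invent. Math. 105 (1991).

\bibitem{Lo} G. Loeper, \emph{Uniqueness of the solution to the Vlasov--Poisson system with bounded density}, J. Math. Pures Appl. 86 (2006).

\bibitem{MV} E. Maderna and A. Venturelli, \emph{Viscosity solutions and hyperbolic motions: a new PDE method for the $N$-body problem}, Ann. of Math. 192 (2020).

\bibitem{Ma} Y. Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}, Amer. J. Math. 127 (2005).

\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations}, Duke Math. J. 133 (2006).

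\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).

\bibitem{Pf} K. Pfaffelmoser, \emph{Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data}, J. Differential Equations 95 (1992).

\bibitem{PT} D. Polimeni and S. Terracini, \emph{On the existence of minimal expansive solutions to the $N$-body problem}, Invent. Math. 238 (2024).

\bibitem{Re} G. Rein, \emph{Collisionless kinetic equations from astrophysics: the Vlasov--Poisson system}, Handbook of Differential Equations: Evolutionary Equations, vol. 3, Elsevier, 2007.

\bibitem{Sca} D. Scarcella, \emph{Biasymptotically quasiperiodic solutions for time-dependent Hamiltonians}, arXiv:2211.11135.

\bibitem{Sca2} D. Scarcella, \emph{Weakly asymptotically quasiperiodic solutions for time-dependent Hamiltonians with a view to celestial mechanics}, arXiv:2211.06768.

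\bibitem{Wu} Y. Wu, \emph{Existence of multisoliton solutions of the gravitational Hartree equation in three dimensions}, Trans. Amer. Math. Soc.

\end{thebibliography}

\end{document}
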